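\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{ques*}{\bf Question}

\begin{document}

\title[Effective divisors for large genus]{The effective cone of moduli of curves and the Weierstrass divisor for large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

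\begin{abstract}
Let $\Mb_g$ be the moduli space of stable curves of genus $g$. We determine its cone of effective divisors up to a universal constant in every direction. For an effective class $a\lambda-\sum b_i\delta_i$ and $1\leq i\leq g/2$, the largest possible value of $b_i/a$ has order $i^2\ln^2(eg/i)$. These orders are reached simultaneously, together with the order $\ln^2g$ for $b_0/a$ found by Bakker--Grushevsky. As an application, we prove that the Weierstrass divisor in $\Mb_{g,1}$ is big for all large $g$. It is therefore neither extremal nor rigid, which answers a question of Chen and of Farkas--Tarasca in the negative.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Mb_g$ $(g\geq4)$ be the moduli space of stable complex curves of genus $g$. Its real Picard group has a basis formed by the Hodge class $\lambda$ and the boundary classes $\delta_0,\dots,\delta_{[g/2]}$. A general curve in $\delta_0$ is irreducible, and for $i\geq1$ a general curve in $\delta_i$ has two components, of genus $i$ and $g-i$. So every divisor class has a unique expression
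\begin{equation}\label{e-class}
D=a\lambda-\sum_{i=0}^{[g/2]}b_i\delta_i .
\end{equation}
A basic problem on $\Mb_g$ is to decide which of these classes are effective; see the survey \cite{CFM13}. The classical example is the Brill--Noether class
\begin{equation}\label{e-BN}
\mathrm{BN}=(g+3)\lambda-\frac{g+1}{6}\delta_0-\sum_{i=1}^{[g/2]}i(g-i)\delta_i,
\end{equation}
which is effective when $g+1$ is composite \cite{EH87}. Most work on the problem concerns the slope of Harris--Morrison \cite{HM90}, which is the infimum of all $s$ such that $s\lambda-\sum_i\delta_i$ is effective. Bakker--Grushevsky \cite{BG26} recently proved that the slope has order $(\ln g)^{-2}$.

The slope describes one plane section of a cone of dimension $[g/2]+2$, and it only sees the smallest of the $b_i$. Here we treat all of the coefficients. Set
\begin{equation}\label{e-L}
L_0=\ln g\qquad\text{and}\qquad L_i=i\ln\left(\frac{eg}{i}\right)\quad\text{for }1\leq i\leq[g/2].
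\end{equation}

\begin{theorem}\label{mt-cone}
There are universal constants $0<c<C$ such that for every $g\geq4$ and every class $D$ as in \eqref{e-class} the following hold.
\begin{enumerate}
\item If $a>0$ and $b_i\leq c\,aL_i^2$ for all $0\leq i\leq[g/2]$, then $D$ is big.
\item If $D$ is pseudoeffective, then $a\geq0$ and $b_i\leq C\,aL_i^2$ for all $0\leq i\leq[g/2]$.
\end{enumerate}
\end{theorem}

\noindent Thus the pseudoeffective cone lies between two simplicial cones. Both contain the boundary classes as edges, and their last edges are spanned by $\lambda-c\sum L_i^2\delta_i$ and $\lambda-C\sum L_i^2\delta_i$. For $i=[g/2]$ the optimal ratio $b_i/a$ has order $g^2$. The class \eqref{e-BN} gives order $g$, and \cite{BG26} gives order $\ln^2g$.

Theorem \ref{mt-cone} can also be read as a statement on families of stable curves over a complete curve. If the general fibre is smooth, Moriwaki's inequality \cite{Mor98} says that
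\[(8g+4)\deg\lambda\geq g\deg\delta_0+\sum_{i\geq1}4i(g-i)\deg\delta_i,\]
and hyperelliptic families show that it is sharp. So a separating node of type $i$ has weight of order $i$. For families with general moduli the correct weight is much larger.

\begin{corollary}\label{c-family}
Let $g\geq4$. There is a proper closed subset $Z_g\subset\Mb_g$ such that every family over an irreducible complete curve which is not contained in $Z_g$ satisfies
\[\deg\lambda\geq c\sum_{i=0}^{[g/2]}L_i^2\deg\delta_i .\]
For each $i$, the families with $\deg\lambda<2CL_i^2\deg\delta_i$ sweep out a dense subset of $\Mb_g$.
\end{corollary}

Now let $\Mb_{g,1}$ be the moduli space of stable pointed curves. The \emph{Weierstrass divisor} $W\subset\Mb_{g,1}$ is the closure of the locus of smooth curves marked at a Weierstrass point. In small genus, $W$ spans an extremal ray of the effective cone by work of Rulla \cite{Rul01}, Jensen \cite{Jen12,Jen13} and Chen \cite{Chen13}. The general case was raised in \cite[Question 3.2]{Chen18} and in the discussion of \cite[Problem 1]{FT17}.

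\begin{ques*}[Chen, Farkas--Tarasca]
Is the Weierstrass divisor extremal in the effective cone of $\Mb_{g,1}$?
\end{ques*}

We show that for large genus $W$ does not even lie on the boundary of the cone.

\begin{theorem}\label{mt-W}
There is a constant $g_0$ such that for all $g\geq g_0$ the Weierstrass divisor $W\subset\Mb_{g,1}$ is big. In particular it is neither extremal nor rigid.
\end{theorem}

\noindent The proof writes a multiple of $W$ as the sum of a pseudoeffective class and the pullback of
\begin{equation}\label{e-R}
R=(4g+20)\lambda-(g+1)\delta_0-8\sum_{i=1}^{[g/2]}i(g-i)\delta_i .
\end{equation}
The ratio $b_0/a$ of $R$ is about $\frac14$, which is in the range of \cite{BG26}. For $i\geq1$ the ratios $b_i/a$ are about twice those of \eqref{e-BN}, and they grow up to about $g/2$. This is where Theorem \ref{mt-cone} is needed.

\begin{rem*}
Eisenbud--Harris \cite{EH89} showed that the classes of pointed Brill--Noether divisors are non-negative combinations of $W$ and the pullback of $\mathrm{BN}$. For large $g$ the class $\mathrm{BN}$ is big by Theorem \ref{mt-cone}. So by Theorem \ref{mt-W}, every such divisor which dominates $\Mb_g$ is big.
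\end{rem*}

Both halves of the proof of Theorem \ref{mt-cone} build on the methods of \cite{BG26}. There, divisors are produced by counting the conditions imposed along the boundary, an idea going back to Tai \cite{Tai82}, and they are obstructed by plumbing discs. The two estimates for $b_0$ are due to Bakker--Grushevsky, and we quote their existence result. Our contribution concerns the separating divisors, for which we get matching bounds one at a time.

On one side, the proportion of sections lost along $\delta_i$ is bounded by the expected number of short geodesics which cut off genus $i$ on a Weil--Petersson random surface. This number is small up to lengths of order $L_i$. On the other side, we show that every hyperbolic surface with systole at least $1$ has a curve which cuts off genus $i$ and has extremal length $O(L_i)$. A maximum principle reduces the general case to such surfaces.

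\begin{rem*}
The constants $c$ and $C$ that we obtain do not match, and we have not computed $g_0$. It would be interesting to know the first genus in which $W$ is not extremal.
\end{rem*}

\subsection*{Notations}
For non-negative quantities, $f_1\prec f_2$ and $f_2\succ f_1$ mean that $f_1\leq C'f_2$ for a constant $C'$ which depends on nothing. We write $f_1\asymp f_2$ when both $f_1\prec f_2$ and $f_1\succ f_2$ hold. The imaginary unit is $\bi$, and $\D$ is the unit disc.

\subsection*{Plan of the paper}
Section \ref{s-pre} collects the known results that we use. Part (1) of Theorem \ref{mt-cone} is proved in Section \ref{s-big}. Section \ref{s-annuli} constructs separating annuli of prescribed type. They are used in Section \ref{s-van} to prove Part (2) of Theorem \ref{mt-cone}, and Corollary \ref{c-family} follows. Section \ref{s-W} proves Theorem \ref{mt-W}, using only Part (1).

\tableofcontents

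\section{Preliminaries}\label{s-pre}

We work over the complex numbers. A general reference for moduli of curves is \cite{ACG11}.

\subsection*{Divisor classes}
We identify real divisor classes on the stack $\Mb_{g,n}$ with those on its coarse space $\overline{M}_{g,n}$, which is normal, projective and $\Q$-factorial. The reduced boundary divisor $\Delta_i\subset\overline{M}_g$ has class $e_i\delta_i$, where $e_1=2$ and $e_i=1$ for $i\neq1$. Let $\delta$ be the total boundary class and $\psi$ the cotangent class on $\Mb_{g,1}$. The class
\[\kappa=12\lambda-\delta\ \text{ on }\Mb_g,\qquad \kappa=12\lambda-\delta+\psi\ \text{ on }\Mb_{g,1}\]
is ample. The class $\lambda$ is big on $\Mb_g$, and $\psi$ is nef and big on $\Mb_{g,1}$. For $i\geq1$ the gluing map $\xi_i:\overline{M}_{i,1}\times\overline{M}_{g-i,1}\to\Delta_i$ is finite and surjective. Writing primes for classes from the two factors, we have
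\begin{equation}\label{e-glue}
\xi_i^*\kappa=\kappa'+\kappa'',\qquad \xi_i^*\delta_i=-\psi'-\psi''+(\text{an effective class}).
\end{equation}

If a prime divisor of $\Mb_g$ is not contained in the boundary, then its class \eqref{e-class} satisfies
\begin{equation}\label{e-koecher}
a>0\qquad\text{and}\qquad b_j\geq0\ \text{ for all }j;
\end{equation}
see \cite{HM90}. Indeed, $\lambda$ is ample on the normalized Satake compactification of $\M_g$, whose boundary has codimension at least two, so sections of powers of $\lambda$ on $\M_g$ extend.

We use the following half of the main theorem of Bakker--Grushevsky.

\begin{theorem}[{\cite[Theorem 1.1]{BG26}}]\label{t-BG}
There is a universal constant $c_0>0$ such that $\lambda-c_0(\ln g)^2\delta$ is pseudoeffective on $\Mb_g$ for all $g\geq4$.
\end{theorem}

\subsection*{Volumes of divisors}
Let $Y$ be a projective variety of dimension $d$. The volume $\vol(D)=\lim d!\,h^0(Y,mD)/m^d$ extends continuously to real classes. It is positive exactly on big classes, it does not decrease when an effective class is added, and it equals $D^d$ when $D$ is nef \cite{Laz04}.

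\begin{theorem}[{\cite[Theorems A and B]{BFJ09}}]\label{t-BFJ}
Let $Y$ be normal, projective and $\Q$-factorial of dimension $d$. For a big class $D$, a prime divisor $E$ and $t\geq0$,
\[\vol(D)-\vol(D-tE)\leq d\int_0^t\vol\big((D-xE)|_E\big)\,dx .\]
\end{theorem}

\noindent This form of the result is \cite[Lemma 2.3 and Remark 2.4]{BG26}. One passes to a resolution of $Y$, on which the restricted volumes of pulled-back classes along exceptional divisors are zero.

By \cite{BDPP13}, applied on a resolution, a class is pseudoeffective if and only if it has non-negative degree on the general member of every covering family of irreducible curves.

\subsection*{Weil--Petersson volumes}
By Mirzakhani \cite{Mirz07}, the Weil--Petersson volumes of the moduli spaces of closed hyperbolic surfaces, and of those with one boundary geodesic of length $y$, are the stack integrals
\begin{equation}\label{e-V}
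V_g=\int_{\Mb_g}\frac{(2\pi^2\kappa)^{3g-3}}{(3g-3)!},\qquad
V_{h,1}(y)=\int_{\Mb_{h,1}}\frac{\left(2\pi^2\kappa+\frac{y^2}{2}\psi\right)^{3h-2}}{(3h-2)!}.
\end{equation}
Put $V_{h,1}=V_{h,1}(0)$.

\begin{theorem}\label{t-vol}
Let $g\geq2$, $h\geq1$ and $y\geq0$.
\begin{enumerate}
\item \cite[Lemma 3.2]{Mirz13} We have $V_{h,1}(y)\leq e^{y/2}V_{h,1}$.
\item \cite{MZ15} We have
\[V_g\asymp\frac{(2g-3)!\,(4\pi^2)^{2g-3}}{\sqrt g}\qquad\text{and}\qquad V_{h,1}\asymp\frac{(2h-2)!\,(4\pi^2)^{2h-2}}{\sqrt h}.\]
\end{enumerate}
\end{theorem}

\subsection*{Annuli}
Let $X$ be a closed Riemann surface of genus $g\geq2$, and let $\sys(X)$ be the systole of its hyperbolic metric. An \emph{annulus of modulus $M$} in $X$ is an open subset biholomorphic to $\{e^{-2\pi M}<|z|<1\}$. It has \emph{type $0$} if its core curve is non-separating. It has \emph{type $i$}, where $1\leq i\leq[g/2]$, if its core curve separates $X$ into pieces of genus $i$ and $g-i$.

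By the collar lemma \cite[Chapter 4]{Bus92}, a simple closed geodesic of length $\ell$ is the core of an annulus of modulus
\begin{equation}\label{e-collar}
\frac2\ell\arctan\frac1{\sinh(\ell/2)} .
\end{equation}
This number is larger than $2$ when $\ell\leq1$.

\begin{theorem}[{\cite[(3.17)]{BS94}}]\label{t-BS}
Every closed Riemann surface of genus $g\geq2$ contains an annulus of type $0$ and modulus $\succ1/\ln g$.
\end{theorem}

\subsection*{The Hodge metric and plumbing}
The product $\frac{\bi}{2}\int_X\alpha\wedge\bar\beta$ on holomorphic one-forms defines the Hodge metric $\|\cdot\|$ on $\lambda$ over $\M_g$. If $\omega_1,\dots,\omega_g$ is a normalized basis with period matrix $\tau$, then $\|\omega_1\wedge\dots\wedge\omega_g\|^2=\det\operatorname{Im}\tau$. The metric has logarithmic growth at the boundary \cite{Sch73}. That is, if the boundary is given by $t_1\cdots t_m=0$ in a local chart of $\Mb_g$ and $\sigma$ is a frame of $\lambda$ there, then locally
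\begin{equation}\label{e-log}
\|\sigma\|^2\leq\mathrm{const}\cdot\Big(1+\sum_l\big|\ln|t_l|\big|\Big)^{g}.
\end{equation}

Let $\sA=\{q_0<|z|<1\}\subset X$ be an annulus of type $j$ whose coordinate extends to an embedding of a larger annulus. Put $w=q_0/z$. For $q\in\D$, remove $\sA$ from $X$ and glue in
\[\sA_q=\{(z,w)\in\D^2;\ zw=q\}\]
along $|z|=1$ and $|w|=1$. This gives a holomorphic family of stable curves $X_q$, the \emph{plumbing family} of $\sA$. We have $X_{q_0}=X$, and $X_0$ is a point of $\delta_j$. For $q\neq0$ the curve $X_q$ is smooth and contains $\sA_q=\{|q|<|z|<1\}$.

The Kodaira--Spencer class of $q\,\partial_q$ is represented, up to sign, by the vector field $z\,\partial_z$ on $\sA_q$. So if $\omega_\alpha=\sum_{n\in\Z}a_{\alpha,n}z^n\frac{dz}{z}$ on $\sA_q$, then Rauch's variational formula (see \cite{Yam80}) reads
\begin{equation}\label{e-rauch}
q\frac{d\tau_{\alpha\beta}}{dq}=2\pi\bi\sum_{n\in\Z}a_{\alpha,n}\,a_{\beta,-n}.
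\end{equation}

\section{Big divisors from Weil--Petersson volumes}\label{s-big}

The goal of this section is the following result on the separating boundary.

\begin{theorem}\label{t-sep}
For all large $g$, the class
\[\lambda-\frac1{4800\pi^2}\sum_{i=1}^{[g/2]}L_i^2\,\delta_i\]
is big on $\Mb_g$.
\end{theorem}

Part (1) of Theorem \ref{mt-cone} follows at once.

\begin{proof}[Proof of Part (1) of Theorem \ref{mt-cone}]
The boundary classes are effective, so it is enough to find a universal $c>0$ such that $\lambda-c\sum_{i\geq0}L_i^2\delta_i$ is big. For large $g$, take the average of the classes in Theorems \ref{t-BG} and \ref{t-sep}. It is big, and so any $c\leq\frac12\min\{c_0,1/(4800\pi^2)\}$ works. In each of the finitely many remaining genera, $\lambda$ is big and the big cone is open, so it suffices to decrease $c$.
\end{proof}

To prove Theorem \ref{t-sep}, put
\[\mathcal{E}_i(T)=\frac1{V_g}\int_0^TV_{i,1}(y)V_{g-i,1}(y)\,y\,dy .\]
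By Mirzakhani's integration formula (see \cite{Mirz13}) this is, up to a bounded factor, the expected number of simple closed geodesics of length at most $T$ which cut off genus $i$ on a Weil--Petersson random surface. Such expectations were used in \cite{Mirz13,NWX23} to study short separating geodesics. The next lemma is the estimate of \cite[Section 2.4]{BG26}, with a separate parameter for each boundary divisor.

\begin{lemma}\label{l-moment}
If $T_1,\dots,T_{[g/2]}\geq0$ satisfy $\sum_i\mathcal{E}_i(T_i)<1$, then the class $2\pi^2\kappa-\frac12\sum_{i\geq1}T_i^2\delta_i$ is big.
\end{lemma}

\begin{proof}
Write $\Omega=2\pi^2\kappa$ and $d=3g-3$, so that $\vol(\Omega)=d!\,V_g$. Let $t_i\geq0$ be rational and let $m$ be sufficiently divisible. Inside $H^0(m\kappa)$ we have
\[H^0\Big(m\big(\kappa-\textstyle\sum_it_i\delta_i\big)\Big)=\bigcap_iH^0\big(m(\kappa-t_i\delta_i)\big).\]
The codimension of an intersection is at most the sum of the codimensions. By homogeneity and continuity of the volume, for all real $t_i\geq0$ we get
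\begin{equation}\label{e-union}
\vol(\Omega)-\vol\Big(\Omega-\sum_it_i\delta_i\Big)\leq\sum_i\big(\vol(\Omega)-\vol(\Omega-t_i\delta_i)\big).
\end{equation}

Fix $i$. Since $[\Delta_i]=e_i\delta_i$ and $\xi_i$ is finite and surjective, Theorem \ref{t-BFJ} gives
\[\vol(\Omega)-\vol(\Omega-t\delta_i)\leq\frac d{e_i}\int_0^t\vol\big(\xi_i^*(\Omega-x\delta_i)\big)\,dx .\]
By \eqref{e-glue}, the class $\xi_i^*(\Omega-x\delta_i)$ is obtained from the nef class
\[(2\pi^2\kappa'+x\psi')+(2\pi^2\kappa''+x\psi'')\]
by subtracting an effective class. A general point of the stack $\Mb_{i,1}\times\Mb_{g-i,1}$ has $e_i$ automorphisms. So by \eqref{e-V}, with $x=y^2/2$, this nef class has top self-intersection $e_i\,(d-1)!\,V_{i,1}(y)V_{g-i,1}(y)$ on the coarse space. Therefore
\[\vol(\Omega)-\vol\left(\Omega-\tfrac12T^2\delta_i\right)\leq d!\int_0^TV_{i,1}(y)V_{g-i,1}(y)\,y\,dy=\mathcal{E}_i(T)\vol(\Omega).\]
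By \eqref{e-union}, the class in the lemma has volume at least $\big(1-\sum_i\mathcal{E}_i(T_i)\big)\vol(\Omega)$, which is positive.
\end{proof}

\begin{lemma}\label{l-E}
For $g\geq4$, $1\leq i\leq[g/2]$ and $T\geq0$,
\[\mathcal{E}_i(T)\prec e^{2T}\left(\frac ig\right)^{i}.\]
\end{lemma}

\begin{proof}
By Part (2) of Theorem \ref{t-vol},
\[\frac{V_{i,1}V_{g-i,1}}{V_g}\prec\frac{(2i-2)!\,(2g-2i-2)!}{(2g-3)!}=\frac1{2i-1}\binom{2g-3}{2i-1}^{-1}.\]
Since $0\leq i-1\leq g-3$, Vandermonde's identity gives
\[\binom{2g-3}{2i-1}\geq\binom gi\binom{g-3}{i-1}\geq\binom gi\geq\left(\frac gi\right)^i .\]
It remains to apply Part (1) of Theorem \ref{t-vol} and the bound $\int_0^Tye^y\,dy\leq e^{2T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sep}]
Take $T_i=L_i/10$. Since $g/i\geq2$, we have $\ln(eg/i)\leq\frac52\ln(g/i)$, and hence $e^{2T_i}\leq(g/i)^{i/2}$. By Lemma \ref{l-E},
\[\sum_{i=1}^{[g/2]}\mathcal{E}_i(T_i)\prec\sum_{i=1}^{[g/2]}\left(\frac ig\right)^{i/2}.\]
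The $i$-th term on the right is at most $2^{-i/2}$, and it tends to $0$ for fixed $i$. So the sum tends to $0$ as $g\to\infty$. By Lemma \ref{l-moment}, the class $2\pi^2\kappa-\frac1{200}\sum_{i\geq1}L_i^2\delta_i$ is big for large $g$. Adding $2\pi^2\delta$ and dividing by $24\pi^2$ gives the theorem.
\end{proof}

\section{Separating annuli of prescribed type}\label{s-annuli}

This section is purely geometric. It shows that the scale $L_i$, which came from random surfaces in Section \ref{s-big}, is enough on every thick surface.

\begin{theorem}\label{t-annuli}
Let $X$ be a closed hyperbolic surface of genus $g\geq2$ with $\sys(X)\geq1$. For every $1\leq i\leq[g/2]$, the surface $X$ contains an annulus of type $i$ and modulus $\succ1/L_i$.
\end{theorem}

\noindent For logarithmic bounds on null-homologous curves of unspecified type, see \cite{Sab08,CHM15}.

We first triangulate $X$. Take a maximal $\frac1{10}$-separated subset of $X$, form its Delaunay decomposition, and cut the cells into triangles along diagonals. Every triangle has sides of length at least $\frac1{10}$ and is inscribed in a circle of radius at most $\frac1{10}$. Such triangles form a compact family of non-degenerate triangles. Since $\sys(X)\geq1$, the triangulation is simplicial. Hence there is a universal integer $K\geq2$ with the following properties:
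\begin{enumerate}
\item the $1$-skeleton $\Gamma$ has $N\leq Kg$ vertices, each of degree at most $K$;
\item $X$ is $K$-bi-Lipschitz to the surface obtained by making every triangle Euclidean and equilateral with side $1$.
\end{enumerate}

\begin{lemma}\label{l-graph}
For every $1\leq i\leq[g/2]$ there is a connected subgraph $Q\subset\Gamma$ with $\prec L_i$ edges whose regular neighbourhood has genus $i$ and one boundary component.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t-annuli}]
Let $Q$ be as in Lemma \ref{l-graph}. It is a full subcomplex of the barycentric subdivision. Let $\varphi$ be the function which is affine on the triangles of this subdivision in the equilateral structure, equals $0$ at the vertices in $Q$, and equals $1$ at all other vertices. Then $\{\varphi\leq\frac12\}$ is a regular neighbourhood of $Q$, and
\[\sA=\{0<\varphi<1\}\cong\{\varphi=\tfrac12\}\times(0,1).\]
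So $\sA$ is an annulus of type $i$.

By (1), only $\prec L_i$ triangles meet $Q$, and they cover $\sA$. By (2), we get $\int_{\sA}|\nabla\varphi|^2\prec L_i$. Every path which joins the two ends of $\sA$ has length at least $1$ in the conformal metric $|\nabla\varphi|\,ds$. The modulus of $\sA$ is the extremal length of this family of paths, so it is at least $\big(\int_{\sA}|\nabla\varphi|^2\big)^{-1}\succ1/L_i$.
\end{proof}

We now prove the lemma. The method is the region growing argument of Leighton--Rao \cite{LR99} and Garg--Vazirani--Yannakakis \cite{GVY96}. We start the regions from connected sets of size about $i$, which is what gives $\ln(eg/i)$ in place of $\ln g$.

\begin{proof}[Proof of Lemma \ref{l-graph}]
For a subgraph $P\subset\Gamma$, let $\gamma(P)$ be half the rank of the intersection form of $X$ pulled back to $H_1(P;\R)$. Then $\gamma(\Gamma)=g$. The function $\gamma$ is monotone under inclusion, and it is additive over vertex-disjoint subgraphs. Deleting an edge lowers $\gamma$ by at most $1$, because restriction to a hyperplane lowers the rank of an alternating form by at most $2$.

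\smallskip
\noindent\emph{Step 1: seeds.} Put $s=\lceil2Ni/g\rceil$. Then $s\leq N$ and $s\prec i$.

A tree with degrees at most $K$ and at least $s$ vertices can be partitioned into subtrees, each having between $s$ and $Ks$ vertices. Indeed, suppose that it has more than $Ks$ vertices, and root it at a leaf. Choose a vertex farthest from the root among those with at least $s$ descendants, counting the vertex itself. These descendants number at most $1+(K-1)(s-1)\leq(K-1)s$. Removing them leaves a tree with more than $s$ vertices, and we continue by induction.

Apply this to a spanning tree of $\Gamma$. We obtain disjoint trees $S_1,\dots,S_m$ which cover all vertices, and
\begin{equation}\label{e-m}
m\leq\frac Ns\leq\frac g{2i}.
\end{equation}

\smallskip
\noindent\emph{Step 2: regions.} Put $\eps=1/(4K^2)$. We define sets of vertices $U_1,\dots,U_m$ in turn. Let $\Gamma_j$ be the subgraph induced on the vertices outside $U_1\cup\dots\cup U_{j-1}$. Let $B_j(r)$ be the set of vertices at distance at most $r$ in $\Gamma_j$ from $S_j\cap\Gamma_j$; it is empty if $S_j\cap\Gamma_j$ is. Let $r_j$ be the least integer $r\geq0$ with
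\[|B_j(r+1)|+s\leq(1+\eps)\big(|B_j(r)|+s\big),\]
and set $U_j=B_j(r_j)$. By minimality, $s(1+\eps)^{r_j}\leq|U_j|+s\leq2N$. Since $2N/s\leq g/i$, we have
\begin{equation}\label{e-r}
r_j\prec\ln(g/i).
\end{equation}

The sets $U_j$ partition the vertices of $\Gamma$, because the vertices of $S_j$ lie in $U_1\cup\dots\cup U_j$. An edge from $U_j$ to a later region ends in $B_j(r_j+1)\setminus B_j(r_j)$, so there are at most $K\eps(|U_j|+s)$ such edges. The total number of edges between different regions is therefore at most
\[K\eps(N+ms)\leq2K\eps N\leq\frac g2 .\]
Deleting them leaves the disjoint union of the induced subgraphs $\Gamma[U_j]$. So $\sum_j\gamma(\Gamma[U_j])\geq g/2$. By \eqref{e-m}, there is an index $j$ with $\gamma(\Gamma[U_j])\geq i$.

\smallskip
\noindent\emph{Step 3: choice of $2i$ cycles.} For this $j$ let $P=\Gamma[U_j]\cup S_j$. The graph $P$ is connected, $\gamma(P)\geq i$, and every vertex of $P$ is within distance $r_j$ of $S_j$ in $P$. By breadth-first search, extend $S_j$ to a spanning tree $S$ of $P$ in which every vertex is within distance $r_j$ of $S_j$.

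Every edge $e$ of $P$ outside $S$ closes a unique cycle $z_e$ in $S\cup e$, and these cycles form a basis of $H_1(P;\R)$. The alternating matrix $(z_e\cdot z_{e'})$ has rank $2\gamma(P)$, so it has a non-zero principal Pfaffian of that size. Expanding along a row repeatedly, we find a non-zero principal Pfaffian of size exactly $2i$.

Let $Q$ be the union of $S_j$, the corresponding $2i$ edges, and the paths in $S$ from their endpoints to $S_j$. Then $Q$ is connected, $H_1(Q;\R)$ has dimension $2i$, and its intersection form is non-degenerate. So a regular neighbourhood of $Q$ has genus $i$ and one boundary component. By \eqref{e-r}, the number of edges of $Q$ is at most $Ks+2i+4ir_j\prec L_i$.
\end{proof}

\section{Vanishing orders along the boundary}\label{s-van}

In this section we bound the vanishing order of a section of $\lambda^k$ by the moduli of annuli on a single surface. The result is a version of the plumbing argument of \cite[Section 3]{BG26}, with explicit constants and for nodes of every type. The use of the maximum of the norm is classical for Siegel modular forms.

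\begin{theorem}\label{t-max}
Let $k\geq1$, and let $G\neq0$ be a section of $\lambda^k$ on $\Mb_g$ which vanishes to order at least $\beta_j\geq1$ along $\delta_j$ for every $j$. Then there is a smooth curve $X$ of genus $g$ such that every annulus in $X$ of type $j$ and modulus $M$ satisfies
\[\frac{\beta_j}k\leq\frac1{4\pi M}+\frac1{48M^2}.\]
\end{theorem}

We first draw the consequences.

\begin{proof}[Proof of Part (2) of Theorem \ref{mt-cone}]
The inequalities in Part (2) define a closed convex cone which contains the boundary classes. So we may assume that $D$ is a positive multiple of a prime divisor not contained in the boundary. Then \eqref{e-koecher} holds. Passing to a further multiple, we may assume that $D$ is cut out by a section $F$ of $\lambda^a$ which vanishes to order $b_j$ along each $\delta_j$.

Since $\kappa=12\lambda-\delta$ is ample, we may also assume that there is a section $F_0\neq0$ of $\lambda^{12a}$ which vanishes to order at least $a$ along each $\delta_j$. Apply Theorem \ref{t-max} to $G=FF_0$, with $k=13a$ and $\beta_j=b_j+a$. On the resulting surface $X$, every annulus of type $j$ and modulus $M$ satisfies
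\begin{equation}\label{e-key}
\frac1{13}\left(1+\frac{b_j}a\right)\leq\frac1{4\pi M}+\frac1{48M^2}.
\end{equation}

The left side is at least $\frac1{13}$, and the right side is less than $\frac1{13}$ when $M\geq2$. By \eqref{e-collar} it follows that $\sys(X)>1$. Theorems \ref{t-BS} and \ref{t-annuli} now give, for each $0\leq i\leq[g/2]$, an annulus in $X$ of type $i$ and modulus $\succ1/L_i$. Since $L_i\geq1$, inequality \eqref{e-key} yields $b_i/a\prec L_i+L_i^2\prec L_i^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-family}]
The big class $\lambda-c\sum L_i^2\delta_i$ is represented by an effective real divisor, and we let $Z_g$ be its support. The class $\lambda-2CL_i^2\delta_i$ is not pseudoeffective, so by \cite{BDPP13} it is negative on a covering family of curves.
\end{proof}

Theorem \ref{t-max} rests on a curvature bound which does not depend on the genus; compare \cite[Proposition 3.1]{BG26}. For a plumbing family $X_q$, write $q=e^{-x+\bi\theta}$ with $x>0$, and let $\Delta=\partial_x^2+\partial_\theta^2$.

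\begin{lemma}\label{l-curv}
Let $\sigma$ be a nowhere vanishing holomorphic section of $\lambda$ along a plumbing family. Then for $q\neq0$,
\[-\Delta\ln\|\sigma\|^2\leq\frac1{x^2}+\frac{\pi^2}{3x^3}.\]
\end{lemma}

\begin{proof}
Locally $\ln\|\sigma\|^2$ differs from $\ln\det Y$ by a harmonic function, where $Y=\operatorname{Im}\tau$. With $\tau'=d\tau/dq$ we have
\[-\Delta\ln\det Y=|q|^2\tr\big(Y^{-1}\tau'\,Y^{-1}\overline{\tau'}\big)=\big\|Y^{-1/2}(q\tau')Y^{-1/2}\big\|_{\mathrm{HS}}^2,\]
where $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm. Fix $q$. The forms $\eta_\alpha=\sum_\beta(Y^{-1/2})_{\alpha\beta}\,\omega_\beta$ are orthonormal on $X_q$. Expand them on $\sA_q$ as $\eta_\alpha=\sum_nc_{\alpha,n}z^n\frac{dz}z$. By \eqref{e-rauch},
\begin{equation}\label{e-HS}
-\Delta\ln\|\sigma\|^2=4\pi^2\sum_{\alpha,\beta}\Big|\sum_nc_{\alpha,n}\,c_{\beta,-n}\Big|^2 .
\end{equation}

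The forms $z^n\frac{dz}z$ are orthogonal on $\sA_q$. Their squared norms are $\nu_0=2\pi x$ and $\nu_n=\pi(1-e^{-2nx})/n$ for $n\neq0$. In particular
\[\nu_n\nu_{-n}=\frac{4\pi^2\sinh^2(nx)}{n^2}\qquad(n\neq0).\]
The matrix $U_{n\alpha}=c_{\alpha,n}\sqrt{\nu_n}$ represents restriction of forms from $X_q$ to $\sA_q$ in orthonormal bases. So it has operator norm at most $1$, and the same holds for its transpose $U^t$.

Let $J$ be the matrix with $J_{n,-n}=(\nu_n\nu_{-n})^{-1/2}$ and all other entries zero. The right side of \eqref{e-HS} equals $4\pi^2\|U^tJU\|_{\mathrm{HS}}^2$, which is at most
\[4\pi^2\|J\|_{\mathrm{HS}}^2=\frac1{x^2}+2\sum_{n\geq1}\frac{n^2}{\sinh^2(nx)}.\]
Since $t/\sinh t$ is decreasing, the last sum is at most
\[\frac1{x^3}\int_0^\infty\frac{t^2}{\sinh^2t}\,dt=\frac{\pi^2}{6x^3}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-max}]
The section $G$ vanishes along every boundary divisor. So by \eqref{e-log}, the function $\|G\|$ on $\M_g$ tends to $0$ at the boundary. It therefore attains a positive maximum at some smooth curve $X$.

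Let $\sA\subset X$ be an annulus of type $j$ and modulus $M$. By shrinking $\sA$ slightly and passing to the limit, we may assume that its plumbing family $X_q$ is defined. The curve $X$ is the fibre at $x=x_0$, $\theta=0$, where $x_0=2\pi M$. Put
\[u(x,\theta)=\ln\|G(X_q)\|^2,\qquad\mu(x)=\max_\theta u(x,\theta),\qquad p(x)=-\ln x+\frac{\pi^2}{6x}.\]
Then $p''(x)$ is the right side of the inequality in Lemma \ref{l-curv}. Write $G(X_q)=f(q)\sigma^k$, with $\sigma$ a frame of $\lambda$ over $\D$. The function $f$ is holomorphic and not identically zero. So $u+kp$ is subharmonic, and by the three circles theorem $\mu+kp$ is convex on $(0,\infty)$.

The function $f$ vanishes to order at least $\beta_j$ at $q=0$. By \eqref{e-log},
\[\mu(x)+kp(x)\leq-2\beta_jx+o(x)\qquad\text{as }x\to\infty .\]
Hence every difference quotient of the convex function $\mu+kp$ is at most $-2\beta_j$. For $0<x<x_0$ we have $\mu(x)\leq\mu(x_0)$ by the choice of $X$, and so
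\[k\,\frac{p(x_0)-p(x)}{x_0-x}\leq-2\beta_j .\]
Letting $x\to x_0$ gives
\[\frac{\beta_j}k\leq-\frac{p'(x_0)}2=\frac1{2x_0}+\frac{\pi^2}{12x_0^2}=\frac1{4\pi M}+\frac1{48M^2}.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{mt-W}}\label{s-W}

Let $\pi:\Mb_{g,1}\to\Mb_g$ be the forgetful map. For $1\leq i\leq g-1$, let $\delta_{i,1}$ be the boundary class of $\Mb_{g,1}$ whose general curve has the marked point on a component of genus $i$. We keep the symbols $\lambda$ and $\delta_0$ for their pullbacks. Then $\pi^*\delta_i=\delta_{i,1}+\delta_{g-i,1}$ for $1\leq i<g/2$, and $\pi^*\delta_{g/2}=\delta_{g/2,1}$ if $g$ is even. Cukierman \cite{Cuk89} computed
\begin{equation}\label{e-W}
W=\binom{g+1}2\psi-\lambda-\sum_{i=1}^{g-1}\binom{g-i+1}2\delta_{i,1}.
\end{equation}
We compare $W$ with the class
\begin{equation}\label{e-Theta}
\Theta=4g(g-1)\psi-12\lambda+\delta_0-\sum_{i=1}^{g-1}4(g-i)(g-i-1)\,\delta_{i,1}.
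\end{equation}
This class and its positivity are known; see \cite{Hain13}. We include a short proof of the fact that we need.

\begin{lemma}\label{l-Theta}
The class $\Theta$ is pseudoeffective.
\end{lemma}

\begin{proof}
By \cite{BDPP13} and base change, it is enough to show that $\deg\Theta\geq0$ for a family of stable pointed curves over a smooth complete curve, with smooth general fibre. Resolving the total space minimally, we get a smooth surface with a semistable fibration, a section $\Sigma$ and a relative canonical class $\omega$. The degree of each boundary class is the number of nodes of the corresponding kind in the fibres. We have
\[-\Sigma^2=\Sigma\cdot\omega=\deg\psi,\qquad\omega^2=\deg(12\lambda-\delta).\]

For a separating node $v$ of a fibre, let $E_v$ be the sum of the components on the side of $v$ which does not meet $\Sigma$. Let $h_v$ be the arithmetic genus of $E_v$, so that $v$ is counted by $\delta_{g-h_v,1}$. The divisor $E_v$ has degree $-1$ and $+1$ on the two components through $v$, and degree $0$ on all other fibre components. Thus
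\[E_v\cdot\Sigma=0,\qquad E_v\cdot\omega=2h_v-1,\qquad E_v^2=-1,\qquad E_v\cdot E_{v'}=0\quad(v\neq v').\]
The divisor
\[Z=(2g-2)\Sigma-\omega-\sum_v(2h_v-1)E_v\]
has degree $0$ on a fibre. So $Z^2\leq0$ by the Hodge index theorem. On the other hand,
\[-Z^2=4g(g-1)\deg\psi-\deg(12\lambda-\delta)-\sum_v(2h_v-1)^2 .\]
Since $(2h-1)^2-1=4h(h-1)$, the right side is $\deg\Theta$.
\end{proof}

\begin{lemma}\label{l-id}
With $R$ as in \eqref{e-R}, we have $8(g-1)W=(g+1)\Theta+\pi^*R$.
\end{lemma}

\begin{proof}
We compute $8(g-1)W-(g+1)\Theta$ from \eqref{e-W} and \eqref{e-Theta}. The coefficient of $\psi$ is $0$. The coefficient of $\lambda$ is $-8(g-1)+12(g+1)=4g+20$, and that of $\delta_0$ is $-(g+1)$. With $h=g-i$, the coefficient of $\delta_{i,1}$ is
\[-4(g-1)h(h+1)+4(g+1)h(h-1)=-8h(g-h)=-8i(g-i).\]
These are the coefficients of $\pi^*R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-W}]
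Write $R$ in the form \eqref{e-class}. Then $b_0/a<\frac14$, and $b_i/a<2i$ for $i\geq1$. Considering $i\leq\sqrt g$ and $i>\sqrt g$ separately, we have
\[\frac{L_i^2}i=i\ln^2\left(\frac{eg}i\right)\geq\min\left\{\frac{\ln^2g}4,\ \sqrt g\right\}\qquad(1\leq i\leq[g/2]).\]
So there is $g_0$ such that $b_i\leq c\,aL_i^2$ for all $g\geq g_0$ and all $i\geq0$. By Part (1) of Theorem \ref{mt-cone}, the class $R$ is big for $g\geq g_0$.

Fix such a $g$ and put $D_0=12\lambda+4g^2\delta$ on $\Mb_g$. By \eqref{e-Theta},
\[\Theta=4g(g-1)\psi-\pi^*D_0+E\]
for an effective combination $E$ of boundary classes. Choose $0<t<1$ so small that $R-tD_0$ is still big. By Lemma \ref{l-id},
\[8(g-1)W=4g(g-1)t\,\psi+(g+1-t)\Theta+tE+\pi^*(R-tD_0).\]
The first term on the right is big. The other three are pseudoeffective, by Lemma \ref{l-Theta} and the choice of $t$. Hence $W$ is big.

A big class lies in the interior of the pseudoeffective cone, so it does not span an extremal ray. Its large multiples move, so $W$ is not rigid.
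\end{proof}

\end{document}
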